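\documentclass[12pt]{amsart}
\usepackage[hmargin=1in,vmargin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\newtheorem{fcor}[fthm]{Corollary}
\renewcommand{\thefthm}{\Alph{fthm}}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gch}{gch}
\DeclareMathOperator{\gdim}{gdim}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\la}{\lambda}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Par}{\mathtt{Par}}
\newcommand{\Pk}{\mathtt{Par}^{(k)}_m}
\newcommand{\M}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
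\newcommand{\q}{\mathsf q}
\newcommand{\core}{\mathfrak c}
\newcommand{\sgn}{\mathsf{sgn}}

\begin{document}
\title[Refined Macdonald positivity]{Refined Macdonald positivity\\
and the failure of $k$-Schur filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the modified Macdonald polynomial of every $k$-bounded
partition is $k$-Schur positive. More generally, let $M$ be a
finite-dimensional graded module over $\C\Sym_m\ltimes\C[X_1,\ldots,X_m]$
whose minimal projective resolution involves only $k$-bounded partitions.
We show that each $k$-Schur coefficient of its character is the rank of an
explicit operator on $M$. This removes the hypothesis from a positivity
theorem of Kato, and it also proves the conjecture of Blasiak, Morse, Pun,
and Summers on $k$-Schur expansions of Catalan functions.

Chen's thesis predicts the stronger property that $M$ is filtered by
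$k$-Schur modules. We prove that this holds for $k\le2$, and that it fails
for every $k\ge3$ once $m$ is sufficiently large.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Lapointe, Lascoux, and Morse~\cite{LLM03} proposed to split Macdonald's
positivity conjecture, now Haiman's theorem~\cite{Hai01}, into two
statements about an intermediate basis: the $k$-Schur functions are Schur
positive, and the Macdonald polynomials of partitions with parts at most
$k$ are $k$-Schur positive. Blasiak, Morse, Pun, and Summers proved the
first statement in~\cite{BMPS}, and the Hall--Littlewood case of the
second in~\cite{BMPS2}. They also showed that the definitions of $k$-Schur
functions by $k$-split polynomials~\cite{LM03}, by strong
tableaux~\cite{LLMS}, and by Catalan functions agree
\cite[Theorem~1.8]{BMPS2}. We write $s^{(k)}_\la$ for these functions and
call their parameter $q$.

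A module-theoretic approach to the second statement appears in the thesis
of Chen~\cite{Che10}, supervised by Haiman. Let
\[
A=\C\Sym_m\ltimes\C[X_1,\ldots,X_m],\qquad \deg X_i=1,
\]
with simple modules $L_\mu$ indexed by the partitions $\mu\in\Par_m$ of
$m$. Let $\Pk$ be the set of those with $\mu_1\le k$, and let $\M^{(k)}_m$
be the category of finite-dimensional graded $A$-modules $M$ with
\begin{equation*}
\ext^\bullet_A(M,L_\mu)=0\qquad(\mu\in\Par_m\setminus\Pk).
\end{equation*}
It contains the Garsia--Haiman modules of $k$-bounded partitions.
Kato~\cite{Kat25} proved that it also contains, for each $\la\in\Pk$, a
module $S_\la$ with simple head, simple socle, and character
$s^{(k)}_\la$. The grading shifts of the $S_\la$ are called Chen--Haiman
modules. Chen's filtration conjecture \cite[Conjecture~5.1.2]{Che10}
asserts that every object of $\M^{(k)}_m$ is filtered by them, which would
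give $k$-Schur positivity.

Kato reduced this to the conjecture that cokernels of injections between
filtered modules are filtered \cite[Conjecture~10.1]{Kat25}. He obtained
both, and hence positivity, for $m\le 2k$, and by computer for $m\le19$.
His method needs a combinatorial hypothesis that fails at $m=20$. (Early
versions of~\cite{Kat25} claimed all $m$, and the result is quoted as
proved in~\cite{KM26}; the current version withdraws the claim.) We
determine what happens in general: positivity always holds, and the
filtration need not exist.

Let $e_\la\in\C\Sym_m$ be a primitive idempotent of type $L_\la$. If the
socle of $S_\la$ is $L_{\la^+}$ in degree $d_k(\la)$, then the part of
$e_{\la^+}Ae_\la$ of that degree is spanned by a single element $a_\la$.

\begin{fthm}[$\doteq$ Theorem~\ref{thm:main}]\label{fthm:main}
Let $k$ and $m$ be arbitrary. The functors $M\mapsto a_\la M$ are exact on
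$\M^{(k)}_m$, and every $M\in\M^{(k)}_m$ satisfies
\[
\gch M=\sum_{\la\in\Pk}q^{-d_k(\la)}\gdim(a_\la M)\,s^{(k)}_\la .
\]
In particular, $\gch M$ is $k$-Schur positive.
\end{fthm}

\begin{fcor}[refined Macdonald positivity $\doteq$
Corollary~\ref{cor:Mac}]\label{fcor:Mac}
For all $k,m$ and $\la\in\Pk$, we have
\[
\omega\widetilde H_\la(t,q)\in\sum_{\mu\in\Pk}\Z_{\ge0}[q,t]\,s^{(k)}_\mu .
\]
\end{fcor}

Catalan functions are Schur positive by~\cite{BMP}. The following
refinement is \cite[Conjecture~1.5]{BMPS2}, where three families of cases
were settled.

\begin{fcor}[$\doteq$ Corollary~\ref{cor:Cat}]\label{fcor:Cat}
Let $\Psi$ be a root ideal of size $n$ and $\mu$ a partition with at most
$n$ parts. If $\mu_i+\#\{j\mid i<j\le n,\ (i,j)\notin\Psi\}\le k$ for all
$i$, then the Catalan function $H(\Psi;\mu)$ is $k$-Schur positive.
\end{fcor}

Theorem~\ref{fthm:main} cannot be upgraded to a filtration.

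\begin{fthm}[$\doteq$ Theorem~\ref{thm:false} $+$
Theorem~\ref{thm:two}]\label{fthm:false}
If $k\le2$, then every object of $\M^{(k)}_m$ is filtered by Chen--Haiman
modules. If $k\ge3$ and $m$ is sufficiently large, then some nonzero object
of $\M^{(k)}_m$ has no Chen--Haiman submodule. For such $(k,m)$, Chen's
filtration conjecture and \cite[Conjecture~10.1]{Kat25} are false.
\end{fthm}

Kato's hypothesis asks that all cycles in a certain weighted graph on $\Pk$
have positive weight. We show that cycles of length two suffice for
Theorem~\ref{fthm:main}, and that their positivity follows from a
monotonicity property of $(k+1)$-cores (Theorem~\ref{thm:mono}). For
$k\ge3$ there are long cycles of very negative weight, and we build the
counterexamples along them.

We use the unconditional results of~\cite{Kat25} listed in
Theorem~\ref{thm:Kato}. We do not identify $s^{(k)}_\la$ with the tableau
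atoms in the original formulation of~\cite{LLM03}. Nor do we decide whether
the Garsia--Haiman modules themselves are always filtered.

Section~\ref{sec:prelim} collects notation and known results.
Section~\ref{sec:core} proves the inequality for cores, and
Section~\ref{sec:mult} deduces Theorem~\ref{fthm:main}.
Section~\ref{sec:maps} constructs the maps used for the counterexamples in
Section~\ref{sec:false}. The two corollaries are derived in
Section~\ref{sec:cons}, and the appendix treats $k\le2$.

\section{Preparatory materials}\label{sec:prelim}

\subsection{Conventions}
The ground field is $\C$. Modules are graded, and maps have degree zero
unless we say otherwise. We put $(\q M)_i=M_{i-1}$ and
$\gdim M=\sum_iq^i\dim M_i$, and $M^\vee$ is the restricted dual. The
conjugate of a partition $\la$ is $\la'$. We fix $k,m\ge1$ and write
$N=k+1$ and $\M=\M^{(k)}_m$. For a matrix $Z$ with entries in $\Z_{\ge0}$,
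we set $d(Z)=\sum_{i,j}\binom{Z_{ij}}2$.

\subsection{Partitions and cores}
Call a box of a partition \emph{short} if its hook length is at most $k$.
For each $k$-bounded $\la$ there is a unique $N$-core $\core(\la)$ with
$\la_i$ short boxes in row $i$~\cite{LM05}. The numbers of short boxes in
its columns form a $k$-bounded partition $\la^{\omega_k}$, and $\omega_k$
is an involution. Put
\[
\la^+=(\la^{\omega_k})',\qquad d_k(\la)=|\core(\la)|-|\la|,\qquad
b_i=b_i(\la)=i-\core(\la)_i\quad(i\ge1).
\]
Let $B=\{b_1<b_2<\cdots\}$. The boxes of $\core(\la)$ correspond to the
pairs $(b,g)$ with $b\in B$, $g\in\Z\setminus B$, and $b<g$. Here $b$
records the row, $g$ the column, and $g-b$ is the hook length. Hence
$B+N\subset B$, and
\begin{equation}\label{eq:step}
\#\bigl(B\cap(b_i,b_i+N]\bigr)=N-\la_i,\qquad b_{i+N-\la_i}=b_i+N .
\end{equation}
Write $B=\bigsqcup_{r=1}^N(\sigma_r+N\Z_{\ge0})$ with
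$\sigma_1<\cdots<\sigma_N$, and define the matrix
\[
Y(\la)_{rj}=\#\{i\le\la'_j\mid b_i\equiv\sigma_r \bmod N\}.
\]

\begin{lem}\label{lem:Y}
The matrix $Y(\la)$ has row sums $\la^+$ and column sums $\la'$, and
$d(Y(\la))=d_k(\la)$.
\end{lem}

\begin{proof}
The column sums are clear. Column $g$ of the core has one short box
$(b,g)$ with $b\equiv\sigma_r$ if $\sigma_r<g$, and none otherwise. Thus
$\la^+_r$ is the number of short boxes with $b\equiv\sigma_r$, which is the
$r$-th row sum. Write $b_i=\sigma_r+Nt_i$. The boxes that are not short are
the $(b_i-Nu,g)$ with $(b_i,g)$ short and $1\le u\le t_i$. Hence
$d_k(\la)=\sum_it_i\la_i=\sum_j\sum_{i\le\la'_j}t_i=d(Y(\la))$.
\end{proof}

\subsection{The algebra $A$ and Chen--Haiman modules}
We normalize $L_{(m)}$ to be trivial. The projective cover of $L_\la$ is
$P_\la=Ae_\la$, and $\gch M=\sum_\la\gdim(e_\la M)s_\la$. The
anti-involution fixing the $X_i$ and inverting permutations makes $M^\vee$
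a left module, and we set $\D M=M^\vee\otimes\sgn$.

Let $H_\bullet(M)$ be the homology of the Koszul complex
$\bigwedge^\bullet\C^m\otimes M$. Then
$\ext^i_A(M,L_\mu)\cong\Hom_{\Sym_m}(H_i(M),L_\mu)$. So a
finite-dimensional $M$ lies in $\M$ exactly when $H_\bullet(M)$ has only
$k$-bounded constituents. Equivalently, its minimal projective resolution,
which is finite, involves only shifts of $P_\nu$ with $\nu\in\Pk$. If two
terms of a short exact sequence lie in $\M$, so does the third. Since
$H_i(\D M)\cong H_{m-i}(M)^*$ as $\Sym_m$-modules, $\D$ preserves $\M$.

\begin{thm}[{Kato~\cite[Theorems~4.4 and~4.12, Corollaries~4.15, 8.7,
and~8.9]{Kat25}}]\label{thm:Kato}
For $\la\in\Pk$ there are modules $S_\la\in\M$ with
$\gch S_\la=s^{(k)}_\la$ and the following properties.
\begin{enumerate}
\item $S_\la$ has head $L_\la$ and socle $\q^{d_k(\la)}L_{\la^+}$, and
$\dim e_\la S_\la=\dim e_{\la^+}S_\la=1$.
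\item The space $e_{\la^+}A_{d_k(\la)}e_\la$ is one-dimensional.
\item $\D S_\la$ is a grading shift of $S_{\la^{\omega_k}}$.
\item There is a filtration $P_\la=F^0\supset F^1\supset\cdots$ with
$\bigcap_iF^i=0$ whose successive quotients are grading shifts of modules
$S_\mu$, $\mu\in\Pk$.
\end{enumerate}
\end{thm}

A finitely generated module is \emph{filtered} if it has a finite or
infinite filtration as in~(4). For any $j$, the $F^i$ then vanish in
degrees $\le j$ when $i$ is large. In~(4), the quotient $F^0/F^1$ has head
$L_\la$, so $\Omega_\la:=\ker(P_\la\to S_\la)$ is filtered.

Let $a_\la$ span the space in~(2), and let $v_\la$ span $e_\la S_\la$.
By~(1), $a_\la S_\la=\C a_\la v_\la$ is nonzero and lies in the socle. Put
$X_+=X_1+\cdots+X_m$.

\begin{lem}\label{lem:basic}
Let $S$ be a Chen--Haiman module.
\begin{enumerate}
\item $X_+S=0$, and $S$ has no proper Chen--Haiman submodule.
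\item A module with simple socle has at most one Chen--Haiman submodule.
\item If $S\subset M\oplus M'$, then $S$ projects injectively to $M$ or to
$M'$.
\end{enumerate}
\end{lem}

\begin{proof}
The central element $X_+$ kills $v_\la$, since $e_\la S_\la=\C v_\la$. A
Chen--Haiman module is determined by its graded socle, which gives~(1).
Two embeddings of $S$ into a module with simple socle agree on the socle
after rescaling. The image of their difference then does not contain the
socle as a composition factor, so it is zero. This gives~(2). For~(3), two
nonzero submodules of $S$ cannot have zero intersection.
\end{proof}

\subsection{Transportation matrices}\label{subsec:wedge}
Following~\cite{Che10}, let $d(\la,\nu)$ be the minimum of $d(Z)$ over all
matrices $Z$ with row sums $\nu$ and column sums $\la'$.

Let $U,V$ be copies of $\C^m$ with bases $u_i,v_j$. By Schur--Weyl duality,
\begin{equation}\label{eq:wedge}
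{\textstyle\bigwedge^m}(U\otimes V\otimes\C[z])
\cong U^{\otimes m}\otimes_{\Sym_m}A\otimes_{\Sym_m}(V^{\otimes m}\otimes\sgn)
\cong\bigoplus_{\nu,\la}\mathbb S_\nu U\otimes e_\nu Ae_\la\otimes
\mathbb S_{\la'}V .
\end{equation}
We identify $e_\nu Ae_\la$ with the space of highest weight vectors of
weight $(\nu,\la')$. A wedge monomial of this weight, having $Z_{ij}$
factors in $u_i\otimes v_j\otimes\C[z]$, has degree at least $d(Z)$.
Equality holds only for
\[
w_Z=\bigwedge_{i,j}\ \bigwedge_{0\le s<Z_{ij}}u_i\otimes v_j\otimes z^s .
\]
This recovers the bound of \cite[Proposition~4.2.8]{Che10}:
\begin{equation}\label{eq:deg}
e_\nu A_je_\la\ne0\quad\Longrightarrow\quad j\ge d(\la,\nu).
\end{equation}

\section{A monotonicity property of cores}\label{sec:core}

\begin{thm}\label{thm:mono}
For distinct $k$-bounded partitions $\la$ and $\mu$, we have
\[
\sum_{i\ge1}\bigl(\core(\la)_i-\core(\mu)_i\bigr)(\la_i-\mu_i)>0 .
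\]
\end{thm}

\begin{proof}
For an integer $t\ge1$, let $T=\{i\mid\core(\la)_i-\core(\mu)_i\ge t\}$. We
show that
\begin{equation}\label{eq:layer}
\sum_{i\in T}(\la_i-\mu_i)>0\qquad\text{whenever }T\ne\emptyset .
\end{equation}
The theorem follows by summing over $t$ and adding the same inequalities
with $\la$ and $\mu$ exchanged.

Put $x_i=b_i(\la)$ and $y_i=b_i(\mu)-t+\frac12$, so that $i\in T$ if and
only if $x_i<y_i$. The two sequences are disjoint, and their union $W$
satisfies $W+N\subset W$. For $z\in\mathbb R$, set
\[
f(z)=\tfrac12\bigl(\#\{i\mid x_i<z\}+\#\{i\mid x_i\le z\}\bigr),
\]
define $g$ in the same way from the $y_i$, and let $h=f-g$. The numbers
\[
h(x_i)=i-\tfrac12-\#\{j\mid y_j<x_i\},\qquad
h(y_i)=\#\{j\mid x_j<y_i\}-i+\tfrac12
\]
are both positive if $i\in T$, and both negative otherwise. Thus the finite
set $E=\{x_i,y_i\mid i\in T\}$ consists of all points of $W$ where $h>0$.
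The subset $E+N$ of $W$ misses $\min E$. Therefore
\begin{equation}\label{eq:shift}
\sum_{z\in E}\bigl(h(z+N)-h(z)\bigr)<0 .
\end{equation}

Let $\dot f(z)=f(z+N)-f(z)$ and $\dot g(z)=g(z+N)-g(z)$. Both are weakly
increasing, because each sequence is a union of arithmetic progressions of
step $N$ that are infinite to the right. By~\eqref{eq:step},
$\dot f(x_i)=N-\la_i$ and $\dot g(y_i)=N-\mu_i$. For $i\in T$ we have
$x_i<y_i$, so
\[
\dot f(x_i)-\dot g(x_i)+\dot f(y_i)-\dot g(y_i)\ \ge\
2\dot f(x_i)-2\dot g(y_i)=2(\mu_i-\la_i).
\]
Summing over $T$ and using~\eqref{eq:shift} gives~\eqref{eq:layer}.
\end{proof}

The next bound is \cite[Lemma~A.2]{Kat25}, stated there for $m\le2k$.
Kato's argument works for all $m$, as follows.

\begin{lem}\label{lem:lower}
For $\la\in\Pk$ and $\nu\in\Par_m$, we have
\[
N\bigl(d(\nu,\la^+)-d_k(\la)\bigr)\ge\sum_ib_i(\la)(\nu_i-\la_i).
\]
\end{lem}

\begin{proof}
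Let $Z$ have row sums $\la^+$ and column sums $\nu'$. For each $j$, the
numbers $\sigma_r+Nu$ with $0\le u<Z_{rj}$ are $\nu'_j$ distinct elements
of $B$. Their sum is at least $b_1+\cdots+b_{\nu'_j}$. Adding over $j$, we
get
\[
Nd(Z)+\sum_r\sigma_r\la^+_r\ge\sum_ib_i\nu_i .
\]
Equality holds for $\nu=\la$ and $Z=Y(\la)$. Subtract this equality and
use Lemma~\ref{lem:Y}.
\end{proof}

\begin{cor}\label{cor:key}
Let $\la,\mu\in\Pk$ be distinct and let $j\in\Z$. Then
\[
e_\la(S_\mu)_j=0\qquad\text{or}\qquad e_{\la^+}(P_\mu)_{j+d_k(\la)}=0 .
\]
\end{cor}

\begin{proof}
Suppose that both spaces are nonzero. A nonzero vector in the first
generates a submodule containing the socle of $S_\mu$, so
$d_k(\mu)-j\ge d(\la,\mu^+)$ by~\eqref{eq:deg}. The second gives
$j+d_k(\la)\ge d(\mu,\la^+)$. Adding these and applying
Lemma~\ref{lem:lower} twice, we find
\[
0\ge N\bigl(d(\la,\mu^+)-d_k(\mu)+d(\mu,\la^+)-d_k(\la)\bigr)
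\ge\sum_i\bigl(\core(\la)_i-\core(\mu)_i\bigr)(\la_i-\mu_i).
\]
This contradicts Theorem~\ref{thm:mono}.
\end{proof}

\section{Multiplicity functors}\label{sec:mult}

Fix $\la\in\Pk$ and write $a=a_\la$. The right module $Q=A/aA$ satisfies
$Q\otimes_AM=M/aM$.

\begin{lem}\label{lem:add}
We have $aS_\mu=0$ for $\mu\ne\la$. If $M'\subset M$ and $M/M'$ is a
Chen--Haiman module, then $M'\cap aM=aM'$.
\end{lem}

\begin{proof}
We may assume that $M/M'=S_\mu$. Lift the projective cover to
$\phi:P_\mu\to M$, so that $M=M'+\phi(P_\mu)$. Fix a degree $j$, and recall
that $a=e_{\la^+}ae_\la$.

If $e_\la(S_\mu)_j=0$, then $e_\la M_j=e_\la M'_j$, and so $aM_j=aM'_j$. If
$e_\la(S_\mu)_j\neq0$ and $\mu\ne\la$, then $a(P_\mu)_j=0$ by
Corollary~\ref{cor:key}, and again $aM_j=aM'_j$. Taking $M'=0$ proves the
first assertion.

The remaining case is $\mu=\la$ and $j=0$. Here $aM_0=aM'_0+\C av$, where
$v$ lifts $v_\la$. As $av\notin M'$, we get $M'\cap aM_0=aM'_0$.
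\end{proof}

Consequently, if $(M:S_\la)_q$ is the graded multiplicity of $S_\la$ in a
filtration of a filtered module $M$, then
\begin{equation}\label{eq:filt}
\gdim aM=q^{d_k(\la)}(M:S_\la)_q .
\end{equation}

\begin{prop}\label{prop:tor}
We have $\Tor^A_i(Q,M)=0$ for all $i>0$ and $M\in\M$.
\end{prop}

\begin{proof}
We first treat filtered modules, by induction on $i$. For a given $i$, it
is enough to treat the $S_\mu$. Indeed, $Q$ has a free resolution in
nonnegative degrees. Hence, in a fixed degree, $\Tor_i(Q,M)$ agrees with
$\Tor_i(Q,M/F^n)$ for large $n$, and $M/F^n$ has a finite filtration. Now
$\Tor_1(Q,S_\mu)=(\Omega_\mu\cap aP_\mu)/a\Omega_\mu$ vanishes by
Lemma~\ref{lem:add}. For $i\ge1$ we have
$\Tor_{i+1}(Q,S_\mu)\cong\Tor_i(Q,\Omega_\mu)$, and $\Omega_\mu$ is
filtered. This completes the induction.

For $\nu\in\Pk$, the module $\D P_\nu$ is the union of the submodules
$\D(P_\nu/F^n)$. These are filtered by Theorem~\ref{thm:Kato}(3),(4). Since
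$\Tor$ commutes with direct limits, $\Tor_{>0}(Q,\D P_\nu)=0$.

Finally, let $M\in\M$. Applying $\D$ to the minimal projective resolution
of $\D M\in\M$ gives an exact sequence
$0\to M\to I^0\to\cdots\to I^n\to0$, where each $I^j$ is a finite sum of
shifts of modules $\D P_\nu$ with $\nu\in\Pk$. Dimension shifting gives
$\Tor_i(Q,M)\cong\Tor_{i+n}(Q,I^n)=0$ for $i>0$.
\end{proof}

\begin{thm}\label{thm:main}
For $\la\in\Pk$, the functor $M\mapsto a_\la M$ is exact on $\M$. In
particular,
\begin{equation}\label{eq:pure}
M'\cap a_\la M=a_\la M'\qquad(M'\subset M,\ \ M',M\in\M).
\end{equation}
Every $M\in\M$ satisfies
\[
\gch M=\sum_{\la\in\Pk}q^{-d_k(\la)}\gdim(a_\la M)\,s^{(k)}_\la .
\]
\end{thm}

\begin{proof}
By Proposition~\ref{prop:tor}, $M\mapsto M/a_\la M$ is exact on $\M$, and
hence so is $M\mapsto a_\la M$. Let $P^\bullet\to M$ be the minimal
projective resolution. The same proposition shows that
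$P^\bullet/a_\la P^\bullet$ resolves $M/a_\la M$. Therefore
\[
\gdim a_\la M=\sum_i(-1)^i\gdim a_\la P^i
=q^{d_k(\la)}\sum_i(-1)^i(P^i:S_\la)_q
\]
by~\eqref{eq:filt}. The last sum is the coefficient of $s^{(k)}_\la$ in
$\gch M=\sum_i(-1)^i\gch P^i$.
\end{proof}

\section{Maps between Chen--Haiman modules}\label{sec:maps}

In this section and the next, $k\ge3$.

\subsection{Flat matrices}
A $k\times3$ matrix $Z$ is \emph{flat}, with potential $(\alpha,\beta)$, if
$Z_{ij}=\max\{\alpha_i+\beta_j,0\}$ for weakly decreasing
$\alpha\in\Z^k$ and $\beta\in\Z^3$. We consider those whose entries sum to
$m$. The row and column sums of $Z$ are partitions, say $\nu$ and $\la'$.

If $Z'$ is a nonnegative matrix with the same row and column sums, then
\[
\sum Z_{ij}(Z'_{ij}-Z_{ij})\ge\sum(\alpha_i+\beta_j)(Z'_{ij}-Z_{ij})=0,
\]
and so $d(Z')-d(Z)\ge\frac12\sum(Z'_{ij}-Z_{ij})^2$. Thus $Z$ is the unique
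minimizer in the definition of $d(\la,\nu)$, and $w_Z$ spans the weight
space $(\nu,\la')$ of~\eqref{eq:wedge} in degree $d(Z)$. It is a highest
weight vector, because $Z$ decreases weakly along rows and columns. We
conclude that
\begin{equation}\label{eq:aZ}
e_\nu A_je_\la=0\quad(j<d(Z)),\qquad e_\nu A_{d(Z)}e_\la=\C a_Z,
\end{equation}
where $a_Z\ne0$ corresponds to $w_Z$.

Let $C_{r,c}$ be the matrix whose first $r$ rows equal
$(1^c,-c,0,\ldots)$ and whose other rows vanish. Let $R_{r,c}$ be the
matrix whose first $c$ columns equal $(1^r,-r,0,\ldots)$ and whose other
columns vanish.

\begin{lem}\label{lem:move}
Let $Z$ and $Z'$ be flat. If $Z'=Z+C_{r,c}$, then $a_{Z'}\in a_ZA$. If
$Z'=Z+R_{r,c}$, then $a_{Z'}\in Aa_Z$.
\end{lem}

\begin{proof}
By symmetry, we treat the first case. For $i\le r$ we have
$Z_{i,c+1}\ge c>0$, and hence $Z_{ij}-Z_{i,c+1}=\beta_j-\beta_{c+1}$ for
$j\le c$. Apply to $w_Z$ the element
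\[
\xi=\prod_{j=1}^c\bigl(E_{j,c+1}\otimes z^{\beta_j-\beta_{c+1}+j}\bigr)^r
\in U(\mathfrak{gl}(V)[z]).
\]
The factors of $w_{Z'}$ absent from $w_Z$ are the
$u_i\otimes v_j\otimes z^{Z_{ij}}$ with $i\le r$ and $j\le c$. Each can
only arise from $u_i\otimes v_{c+1}\otimes z^{Z_{i,c+1}-j}$. So $w_{Z'}$
has coefficient $\pm(r!)^c$ in $\xi w_Z$. As $w_{Z'}$ spans its weight
space in this degree, $\xi w_Z=\pm(r!)^cw_{Z'}$.

The action of $\xi$ on~\eqref{eq:wedge} comes from an endomorphism of the
left $A$-module
$A\otimes_{\Sym_m}(V^{\otimes m}\otimes\sgn)
=\bigoplus_\la Ae_\la\otimes\mathbb S_{\la'}V$. Such an endomorphism is a
matrix of right multiplications, and so $a_{Z'}\in a_ZA$.
\end{proof}

\subsection{A two-dimensional family}
Fix $\epsilon\in\{0,1\}$. For $p=(p_1,p_2,p_3)\in\Z^3$, set
\[
\la(p)=\bigl(3^{(k-2)p_3+\epsilon},\,2^{(k-1)p_2},\,1^{kp_1}\bigr),\qquad
n_3(p)=(k-2)p_3+\epsilon,\quad n_2(p)=n_3(p)+(k-1)p_2 .
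\]
We always assume that $|\la(p)|=m$ and that $p_1,p_2,p_3$ exceed a
sufficiently large constant depending only on $k$.

The second formula in~\eqref{eq:step} shows how the rows of $\la(p)$ are
distributed among the progressions in $B$. The parts $3$ are dealt
cyclically to the first $k-2$ progressions, the parts $2$ equally to the
first $k-1$, and the parts $1$ equally to the first $k$. Hence
$Y(p):=Y(\la(p))$ is flat, with potential
\[
\alpha=(p_3+\epsilon,p_3,\ldots,p_3,0,-p_2),\qquad\beta=(p_1+p_2,p_2,0).
\]
In particular, we may take $a_{\la(p)}=a_{Y(p)}$. The vectors
\[
\theta_1=(2(k-1),-k,0),\qquad\theta_2=(0,3(k-2),-2(k-1))
\]
preserve the size of $\la(p)$. Comparing entries gives
\begin{equation}\label{eq:theta}
\begin{aligned}
Y(p+\theta_1)&=Y(p)-R_{k-1,2}+(k-1)C_{k,1},\\
Y(p+\theta_2)&=Y(p)-2R_{k-2,3}+(k-2)C_{k-1,2}.
\end{aligned}
\end{equation}
Put $\rho_1=(1^{k-1},-(k-1))$ and $\rho_2=(1^{k-2},-(k-2),0)$. These are
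orthogonal, and
\[
\la(p+\theta_1)^+=\la(p)^+-2\rho_1,\qquad
\la(p+\theta_2)^+=\la(p)^+-6\rho_2 .
\]
For $0\le j,j'\le\max\{k,15\}$, the following matrices are flat with the
indicated potentials, where $\mathbf e_i$ is the $i$-th unit vector:
\begin{equation}\label{eq:table}
\begin{array}{l|l|l}
Y(p)-jR_{k-1,2}-j'R_{k-2,3}&\alpha-j\rho_1-j'\rho_2&\beta+(0,0,j)\\
Y(p)-jC_{k,1}&\alpha&\beta-(j,-j,0)\\
Y(p)-jC_{k-1,2}&\alpha+j\mathbf e_k&\beta-(j,j,-2j)\\
Y(p)+jR_{k-1,1}&\alpha-jk\,\mathbf e_k&\beta+(j,0,0)\\
Y(p)+jR_{k-2,2}&\alpha-j(k-1)\mathbf e_{k-1}-j\mathbf e_k&\beta+(j,j,0)
\end{array}
\end{equation}

We have $Y(p)_{ij}=\alpha_i+\beta_j$ except at $(k,3)$. So if $\Delta$ has
column sums zero, row sums $y$, and $\Delta_{k3}=0$, then
\begin{equation}\label{eq:dZ}
d(Y(p)+\Delta)-d(Y(p))=\langle\alpha,y\rangle+\tfrac12\sum\Delta_{ij}^2 .
\end{equation}
Note that $\langle\alpha,\rho_1\rangle=n_2(p)$ and
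$\langle\alpha,\rho_2\rangle=n_3(p)$. We denote by $S(p,\tau)$ the shift of
$S_{\la(p)}$ whose \emph{socle} lies in degree $\tau$, and we set
\[
\delta_1(p)=-2n_2(p)+k(k-1),\qquad\delta_2(p)=-6n_3(p)+6(k-1)(k-2).
\]

\begin{prop}\label{prop:hom}
For $i=1,2$, there is a nonzero map
$S(p,\tau)\to S(p+\theta_i,\tau+\delta_i(p))$. The map in direction
$\theta_2$ followed by the map in direction $\theta_1$ is zero.
\end{prop}

\begin{proof}
Let $\la=\la(p)$ and $\kappa=\la(p+\theta_i)$. Let $Z$ be $Y(p)-R_{k-1,2}$
if $i=1$, and $Y(p)-2R_{k-2,3}$ if $i=2$. It has row sums $\kappa^+$ and
column sums $\la'$, and $d(Z)=d_k(\la)+\delta_i(p)$ by~\eqref{eq:dZ}. By
\eqref{eq:theta}, \eqref{eq:table}, and Lemma~\ref{lem:move}, we have
\[
a_\la\in Aa_Z,\qquad a_\kappa=a_Zb\quad
\text{for some homogeneous }b\in e_\la Ae_\kappa .
\]
Define a nonzero map $\phi:P_\la\to S(p+\theta_i,d(Z))$ by
$e_\la\mapsto bv_\kappa$. If $\phi(\Omega_\la)\ne0$, then it contains the
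socle, and so $e_{\kappa^+}(\Omega_\la)_{d(Z)}\ne0$. By~\eqref{eq:aZ}, this
gives $a_Z\in\Omega_\la$ and hence $a_\la\in\Omega_\la$, contrary to
$a_\la v_\la\neq0$. Thus $\phi$ factors through $S_\la=S(p,d_k(\la))$.

The composite in the statement changes the socle degree by
\[
\delta_2(p)+\delta_1(p+\theta_2)=\delta_1(p)+\delta_2(p)-2(k-1)(k-2).
\]
On the other hand, $Z''=Y(p)-R_{k-1,2}-2R_{k-2,3}$ is flat, with row sums
$\la(p+\theta_1+\theta_2)^+$ and column sums $\la'$. Since
$\rho_1\perp\rho_2$, we have $d(Z'')=d_k(\la)+\delta_1(p)+\delta_2(p)$.
By~\eqref{eq:aZ}, the image of the composite cannot contain the socle of
the target. Hence it is zero.
\end{proof}

Let $\M_0\subset\M$ consist of the modules killed by $X_+$. We write $O(1)$
for a quantity bounded in terms of $k$ alone.

\begin{prop}\label{prop:back}
Suppose that every object of $\M$ is filtered. For $i=1,2$, there are
$M\in\M_0$ with simple socle and a surjection $M\to S(p,\tau)$ whose kernel
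contains $S(p-5\theta_i,\tau+\delta^-_i(p))$, where
\[
\delta^-_1(p)=10n_2(p)+O(1),\qquad\delta^-_2(p)=30n_3(p)+O(1).
\]
\end{prop}

\begin{proof}
Let $\la=\la(p)$ and $\mu=\la(p-5\theta_i)$. Let $Z$ be
$Y(p)+10R_{k-1,1}$ if $i=1$, and $Y(p)+15R_{k-2,2}$ if $i=2$. It has row
sums $\mu^+$ and column sums $\la'$. By~\eqref{eq:dZ}, the number
$\delta^-_i(p):=d(Z)-d_k(\la)$ has the stated form. By~\eqref{eq:table} and
Lemma~\ref{lem:move}, $a_Z\in Aa_\la$.

Let $J\subset A$ be the ideal generated by the symmetric polynomials of
positive degree, and set
\[
I=\q^{d(Z)}(e_{\mu^+}A/e_{\mu^+}J)^\vee
\cong\q^{d(Z)}\D(P_{\mu^{\omega_k}}/JP_{\mu^{\omega_k}}).
\]
The module $P_{\mu^{\omega_k}}/JP_{\mu^{\omega_k}}$ is finite-dimensional
and has a Koszul resolution by sums of shifts of $P_{\mu^{\omega_k}}$.
Hence $I\in\M_0$. Its socle is $\q^{d(Z)}L_{\mu^+}$.

By~\eqref{eq:aZ}, $a_Z\notin J$. Therefore $a_ZI_0\ne0$, and so
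$a_\la I_0\ne0$. Choose a filtration $0=M^0\subset M^1\subset\cdots$ of $I$
by Chen--Haiman modules. By~\eqref{eq:filt}, some quotient $M^j/M^{j-1}$ is
$S_\la=S(p,d_k(\la))$. The socle forces $M^1\cong S(p-5\theta_i,d(Z))$, and
so $j>1$. A shift of $M^j$ has the required properties.
\end{proof}

\section{Modules without $k$-Schur filtrations}\label{sec:false}

Call a map between objects of $\M_0$ \emph{detecting} if its kernel
contains no Chen--Haiman module. By Lemma~\ref{lem:basic}(1), every nonzero
map from a Chen--Haiman module is detecting. A \emph{chain} is a sequence
of composable detecting maps; their composite may be zero.

\begin{lem}\label{lem:close}
Suppose that there is a chain of $n\ge1$ maps from a Chen--Haiman module
$S$ to $\q^{-c}S$, where $c\ge n$. Then some nonzero object of $\M$ has no
Chen--Haiman submodule.
\end{lem}

\begin{proof}
After inserting identity maps, we have a chain $\phi_i:E_i\to E_{i+1}$
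$(0\le i<c)$ with $E_0=S$ and $E_c=\q^{-c}S$. The $\phi_i$ define an
$A$-linear endomorphism $T$ of degree one of
$M=\bigoplus_{i=0}^{c-1}\q^iE_i$, which permutes the summands cyclically.
Let $\widetilde M$ be the graded module obtained from $M$ by letting each
$X_j$ act as $X_j+T$.

The modules $M$ and $\widetilde M$ have the same Koszul complex $K'$ with
respect to the span of the $X_i-X_j$. Their full Koszul complexes are the
cones of $X_+$ on $K'$. As $X_+M=0$, the homology of $K'$ is a summand of
$H_\bullet(M)$, and so has only $k$-bounded constituents. Hence the same
holds for $H_\bullet(\widetilde M)$, that is, $\widetilde M\in\M$.

On $\widetilde M$, the element $X_+$ acts as $mT$. A Chen--Haiman submodule
of $\widetilde M$ therefore lies in $\ker T=\bigoplus_i\q^i\ker\phi_i$,
where the two actions agree. By Lemma~\ref{lem:basic}(3), it embeds in some
$\q^i\ker\phi_i$. This is impossible.
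\end{proof}

The next lemma turns the modules of Proposition~\ref{prop:back} into
chains.

\begin{lem}\label{lem:link}
Let $M\in\M_0$ have simple socle, let $\varphi:M\to F$ be a surjection onto
a Chen--Haiman module, and let $G\subset\ker\varphi$ be a Chen--Haiman
submodule. Let
\[
F_2\xrightarrow{f_2}F_1\xrightarrow{f_1}F,\qquad
G\xrightarrow{g_1}G_1\xrightarrow{g_2}G_2
\]
be nonzero maps of Chen--Haiman modules with $f_1f_2=0$ and $g_2g_1=0$.
Assume that $F_1$ and $G$ are attached to different partitions. Then there
is a chain of at most four maps from $F_2$ to $G_2$.
\end{lem}

\begin{proof}
\emph{Step 1: $\Hom(G,F_1)=0$.}
We may assume that $F_1=S_\mu$ and $G=\q^jS_\la$. The nonzero vector
$f_1(v_\mu)$ lifts to $e_\mu M_0$. The lift generates a submodule
containing the socle of $M$, which is that of $G$. Thus
$e_{\la^+}(P_\mu)_{j+d_k(\la)}\ne0$. By Corollary~\ref{cor:key},
$e_\la(S_\mu)_j=0$, as needed.

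\emph{Step 2: there are $E\in\M_0$ whose only Chen--Haiman submodule is
$G$, and a nonzero map $\iota:F_*\to E$ with $F_*\in\{F_1,F_2\}$.}
If $f_1$ lifts to $M$, take $E=M$ and let $\iota$ be the lift;
Lemma~\ref{lem:basic}(2) applies. Otherwise take the fiber product
$E=M\times_FF_1\subset M\oplus F_1$ and $\iota=(0,f_2)$. This $E$ is the
kernel of a surjection $M\oplus F_1\to F$, so it lies in $\M_0$, and it
contains $G\oplus0$. Let $S\subset E$ be a Chen--Haiman submodule. If it
projected injectively to $F_1$, the projection would be an isomorphism and
$f_1$ would lift. Hence $S$ projects injectively to $M$, with image $G$. By
Step~1, its projection to $F_1$ is zero, and so $S=G\oplus0$.

\emph{Step 3.}
The map $\pi:E\oplus G_1\to G_2$, $(e,w)\mapsto g_2(w)$, kills the graph of
$g_1$, which is an object of $\M$. Choose $\Gamma$ maximal among the
submodules of $\ker\pi$ that belong to $\M$ and contain this graph. The
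induced map $\bar\pi:(E\oplus G_1)/\Gamma\to G_2$ is detecting, since the
preimage of a Chen--Haiman module in its kernel would contradict
maximality.

We claim that $\Gamma\cap G_1=0$. Let $G_1$ be a shift of $S_\kappa$. If
the claim fails, then $\Gamma$ contains the socle of $G_1$, and hence
$(0,a_\kappa v_\kappa)$. By~\eqref{eq:pure}, this vector equals
$a_\kappa(e,w)$ for some $(e,w)\in e_\kappa\Gamma$. Since
$e_\kappa G_1=\C v_\kappa$, we get $w=v_\kappa$. Then
$\pi(e,w)=g_2(v_\kappa)\ne0$, a contradiction.

Thus $\Gamma$ is the graph of a map $\tilde g:E'\to G_1$ extending $g_1$,
where $E'\subset E$ and $E'\cong\Gamma\in\M_0$. It is detecting, because
the only Chen--Haiman submodule of $E'$ is $G$. If $\iota(F_*)\subset E'$,
we have the chain
\[
F_*\xrightarrow{\iota}E'\xrightarrow{\tilde g}G_1\xrightarrow{g_2}G_2 .
\]
Otherwise the first map in
$F_*\to(E\oplus G_1)/\Gamma\xrightarrow{\bar\pi}G_2$ induced by $\iota$ is
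nonzero, and this is a chain. If $F_*=F_1$, we put $f_2$ in front.
\end{proof}

\begin{thm}\label{thm:false}
Let $k\ge3$. For all sufficiently large $m$, some nonzero object of
$\M^{(k)}_m$ has no Chen--Haiman submodule. For these $m$,
\cite[Conjecture~10.1]{Kat25} fails.
\end{thm}

\begin{proof}
Suppose that every nonzero object of $\M$ has a Chen--Haiman submodule.
The quotient again lies in $\M$, so every object of $\M$ is filtered and
Proposition~\ref{prop:back} applies.

Let $\ell$ be a large integer, to be fixed in terms of $k$, and choose
$\epsilon\equiv m\bmod2$. The greatest common divisor of $k$, $2(k-1)$, and
$3(k-2)$ divides $2$. So for large $m$ there is $p^0$ with $|\la(p^0)|=m$
whose coordinates are as large as we please in terms of $k$ and $\ell$. We
give $p=p^0+\xi\theta_1+\zeta\theta_2$ the coordinates $(\xi,\zeta)$. Then
\[
n_2(p)=n_2(p^0)-k(k-1)\xi+(k-1)(k-2)\zeta,\qquad
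n_3(p)=n_3(p^0)-2(k-1)(k-2)\zeta .
\]
Propositions~\ref{prop:hom} and~\ref{prop:back} provide steps $(1,0)$,
$(0,1)$, $(-5,0)$, and $(0,-5)$. Along each step, the socle degree $\tau$
changes by $\int\eta+O(1)$, where
\[
\eta=-2n_2\,d\xi-6n_3\,d\zeta .
\]
This form differs from $-2(k-1)(k-2)\,\zeta\,d\xi$ by an exact form.

The following three sequences of steps are realized by chains of at most
four maps between the modules $S(p,\tau)$ at their endpoints:
\[
\begin{array}{lll}
\text{(I)}&(0,1),\ (1,0)&\text{with sum }(1,1),\\
\text{(II)}&(0,1),\ (1,0),\ (0,-5),\ (0,1),\ (1,0)&\text{with sum }(2,-3),\\
\text{(III)}&(0,1),\ (1,0),\ (-5,0),\ (0,1),\ (1,0)&\text{with sum }(-3,2).
\end{array}
\]
For~(I), this is Proposition~\ref{prop:hom}. For~(II) and~(III), we apply
Lemma~\ref{lem:link}. The middle step is supplied by
Proposition~\ref{prop:back}, and the two pairs of maps with zero composite
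by Proposition~\ref{prop:hom}. If the middle step starts at $p$, then $F_1$
and $G$ are attached to $p-\theta_1$ and $p-5\theta_i$, which are distinct.

Starting at $p^0$, perform (I) $\ell$ times, then (II) $\ell$ times, then
(III) $\ell$ times. The resulting path is closed and has $12\ell$ steps. It
follows, within bounded distance, the boundary of the triangle with
successive vertices $(0,0)$, $(\ell,\ell)$, $(3\ell,-2\ell)$. Hence
$\oint\zeta\,d\xi=\frac52\ell^2+O(\ell)$. We obtain a chain of at most
$12\ell$ maps from $S(p^0,0)$ to $S(p^0,-c)=\q^{-c}S(p^0,0)$, where
\[
c=5(k-1)(k-2)\ell^2+O(\ell)
\]
and the implied constant depends only on $k$. Fix $\ell$ so that
$c\ge12\ell$. Now Lemma~\ref{lem:close} contradicts our assumption.

Finally, by \cite[Theorem~11.2]{Kat25}, Conjecture~10.1 of that paper would
imply that all objects of $\M$ are filtered.
\end{proof}

\section{Consequences}\label{sec:cons}

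\subsection{Macdonald polynomials}
Let $\mathsf{GH}_\la$ be the Garsia--Haiman module, a bigraded module over
$\C\Sym_m\ltimes\C[X,Y]$. Let $A$ act on $\mathsf{GH}_\la\otimes\sgn$
through the second set of variables, and let $M_{\la,j}$ be the summand of
degree $j$ in the first set. Haiman's results~\cite{Hai01}, in the form
given in \cite[Theorem~11.7 and Corollary~11.8]{Kat25}, say that
\[
\sum_jt^j\gch M_{\la,j}=\omega\widetilde H_\la(t,q),\qquad
\ext^\bullet_A(M_{\la,j},L_\mu)=0\quad(\mu\not\le\la),
\]
where $\le$ is the dominance order and $\omega s_\mu=s_{\mu'}$.

\begin{cor}\label{cor:Mac}
For $\la\in\Pk$, we have
\[
\omega\widetilde H_\la(t,q)=\sum_{\mu\in\Pk}
\Bigl(\sum_jt^jq^{-d_k(\mu)}\gdim a_\mu M_{\la,j}\Bigr)s^{(k)}_\mu ,
\]
and all coefficients belong to $\Z_{\ge0}[q,t]$.
\end{cor}

\begin{proof}
Every $\mu\le\la$ is $k$-bounded, so $M_{\la,j}\in\M$ and
Theorem~\ref{thm:main} applies. As $M_{\la,j}$ lies in nonnegative degrees,
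$a_\mu M_{\la,j}$ lies in degrees $\ge d_k(\mu)$.
\end{proof}

The normalization of~\cite{LLM03,BMPS2} is
$H_\la(t,q)=t^{\mathsf n(\la')}\omega\widetilde H_\la(t^{-1},q)$, where
$\mathsf n(\la')=\sum_i\binom{\la_i}2$. So $H_\la(t,q)$ is $k$-Schur
positive as well.

\begin{ex}
Let $k=2$ and $\la=(1^3)$. Then $M_{\la,0}$ is the sign twist of the
coinvariant algebra, with character $s_{1^3}+(q+q^2)s_{21}+q^3s_3$. The
operator $a_{1^3}$ has rank one, from degree $0$ to degree $1$, and
$a_{21}$ has rank one, from degree $2$ to degree $3$. The character is
therefore $s^{(2)}_{1^3}+q^2s^{(2)}_{21}$.
\end{ex}

\subsection{Catalan functions}
A root ideal of size $n$ is a subset $\Psi$ of
$\Delta^+=\{(i,j)\mid1\le i<j\le n\}$ that is stable under decreasing $i$
and increasing $j$. Its Catalan functions are
$H(\Psi;\mu)=\prod_{(i,j)\in\Psi}(1-qR_{ij})^{-1}s_\mu$, where $R_{ij}$ now
denotes the raising operator.

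\begin{cor}\label{cor:Cat}
Let $\mu$ be a partition of $m$ with at most $n$ parts such that
\[
\mu_i+\#\{j\mid(i,j)\in\Delta^+\setminus\Psi\}\le k\qquad(1\le i\le n).
\]
Then $H(\Psi;\mu)\in\sum_{\la\in\Pk}\Z_{\ge0}[q]\,s^{(k)}_\la$.
\end{cor}

\begin{proof}
Let $G=GL_n$ with upper triangular subgroup $B$, let $V=\C^n$, and let
$\mathfrak n(\Psi)\subset\mathfrak g=\mathfrak{gl}_n$ be spanned by the
$E_{ij}$ with $(i,j)\in\Psi$. Put $T_\Psi=G\times^B\mathfrak n(\Psi)$. For
$\gamma\in\Z^n$, let $\cO(\gamma)$ be the line bundle induced from the
character $-\gamma$ of $B$. For $|\gamma|=m$, set
\[
\cR(\Psi,\gamma)=\bigl(R\Gamma(T_\Psi,\cO(\gamma))\otimes V^{\otimes m}\bigr)^G .
\]
This is a complex of graded $A$-modules, in which $X_i$ acts on the $i$-th
tensor factor through the natural map $x:T_\Psi\to\mathfrak g$. For
dominant $\gamma$ the higher cohomology vanishes
\cite[Theorem~A]{Kat23}; see also \cite[Theorem~1.22]{Kat25}. By the
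Borel--Weil--Bott theorem, $\cR(\Psi,\gamma)$ is then a finite-dimensional
module in nonnegative degrees with character $H(\Psi;\gamma)$.

Let $\mathcal D$ be the triangulated category of complexes $C$ with
$\ext^\bullet_A(C,L_\nu)=0$ for $\nu\notin\Pk$. By Theorem~\ref{thm:main},
it suffices to show that $\cR(\Psi,\mu)\in\mathcal D$. Use the Koszul
resolution of $\cO_{T_\Psi}$ on $T_{\Delta^+}$. It shows that
$\cR(\Psi,\mu)$ is an iterated cone of shifts of complexes
$\cR(\Delta^+,\gamma)$, where $\gamma$ is $\mu$ plus a sum of distinct roots
$\mathbf e_i-\mathbf e_j$ with $(i,j)\in\Delta^+\setminus\Psi$. By
hypothesis, all entries of these $\gamma$ are at most $k$. We prove that
$\cR(\Delta^+,\gamma)\in\mathcal D$ for every $\gamma$ with this property.

Suppose first that $\gamma$ is dominant. If $\gamma_n<0$, the character is
zero. Otherwise, $H^0(T_{\Delta^+},\cO(\gamma))$ is generated in degree
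zero over $\C[\mathfrak g]$ by~\cite{Bro93}. By the first fundamental
theorem of invariant theory, the equivariant polynomial maps
$\mathfrak g\to\operatorname{End}(V^{\otimes m})$ are spanned over
$\C[\mathfrak g]^G$ by the image of $A$. Invariants of positive degree
vanish on $T_{\Delta^+}$. Hence $\cR(\Delta^+,\gamma)$ is a quotient of
$P_\gamma$, with Hall--Littlewood character $H(\Delta^+;\gamma)$. Let
$K_\gamma$ be the largest quotient of $P_\gamma$ whose radical has only
constituents $L_\nu$ with $\nu>\gamma$. It has this same character, and
$\ext^\bullet_A(K_\gamma,L_\nu)=0$ for $\nu\not\le\gamma$
\cite[Theorem~1.10 and Corollary~1.11]{Kat25}. Thus
$\cR(\Delta^+,\gamma)\cong K_\gamma\in\mathcal D$.

For general $\gamma$ we use a standard straightening argument
(cf.~\cite{Bez03}). We induct on $\sum_i\gamma_i^2$, and then on the number
of pairs $i<j$ with $\gamma_i<\gamma_j$. Let $\gamma_i<\gamma_{i+1}$, and
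put $\alpha=\mathbf e_i-\mathbf e_{i+1}$ and
$\Phi=\Delta^+\setminus\{(i,i+1)\}$. For every weight $\gamma'$ there is a
triangle
\[
\q\,\cR(\Delta^+,\gamma'+\alpha)\to\cR(\Delta^+,\gamma')\to\cR(\Phi,\gamma').
\]
The map $T_\Phi\to\mathfrak g$ factors through a $\mathbb P^1$-fibration,
and $\cO(\gamma)$ has degree $\gamma_i-\gamma_{i+1}$ on its fibers. If this
degree is $-1$, then $\cR(\Phi,\gamma)=0$ and $\gamma+\alpha=s_i\gamma$, so
the induction hypothesis applies. Otherwise
$\cR(\Phi,\gamma)\cong\cR(\Phi,s_i\gamma-\alpha)[-1]$ by~\cite{Dem76}. The
triangles for $\gamma$ and $s_i\gamma-\alpha$ then reduce us to the weights
$\gamma+\alpha$, $s_i\gamma-\alpha$, and $s_i\gamma$. All three have
entries at most $k$ and precede $\gamma$ in the induction.
\end{proof}

\appendix
\section{The filtration conjecture for $k\le2$}

\begin{thm}\label{thm:two}
If $k\le2$, then every object of $\M^{(k)}_m$ is filtered, for all $m$.
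\end{thm}

\begin{proof}
Put $e_k(\la,\mu)=\min\{j\mid e_{\mu^+}A_je_\la\ne0\}-d_k(\mu)$. By
\cite[Theorems~10.9 and~11.2]{Kat25}, it suffices to show that $e_k$ has
positive sum along every cycle of at least two distinct elements of $\Pk$.
For $k=1$ there is no such cycle.

Let $k=2$, and let $c(\la)$ be the number of parts of $\la$ equal to $1$.
For a $2\times2$ matrix $Z$, put $w(Z)=Z_{11}-Z_{12}-Z_{21}+Z_{22}$. If $Z$
has row sums $\mu^+$ and column sums $\la'$, then
\[
4\sum Z_{ij}^2=m^2+c(\la)^2+(\mu^+_1-\mu^+_2)^2+w(Z)^2,\qquad
4Z_{22}=m-c(\la)-(\mu^+_1-\mu^+_2)+w(Z).
\]
For $\mu=(2^a1^c)$, formula~\eqref{eq:step} gives
\[
Y:=Y(\mu)=\begin{pmatrix}a+\lceil c/2\rceil&a\\ \lfloor c/2\rfloor&0\end{pmatrix},
\qquad w(Y)\in\{0,1\}.
\]
Comparing the identities for $Z$ and for $Y$, we obtain
\[
8\bigl(d(Z)-d_2(\mu)\bigr)=c(\la)^2-c(\mu)^2+w(Z)^2-w(Y)^2,\qquad
w(Z)\ge w(Y)+c(\la)-c(\mu).
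\]
Since $w(Z)\equiv m\equiv w(Y)\bmod2$, we have $w(Z)^2\ge w(Y)^2$, with
strict inequality if $c(\la)>c(\mu)$. By~\eqref{eq:deg}, it follows that
$8e_2(\la,\mu)\ge c(\la)^2-c(\mu)^2$, again strictly if $c(\la)>c(\mu)$.
The right-hand sides cancel around a cycle, and every cycle has a step
with $c(\la)>c(\mu)$.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{Bez03} R.~Bezrukavnikov, \emph{Quasi-exceptional sets and
equivariant coherent sheaves on the nilpotent cone}, Represent. Theory
\textbf{7} (2003), 1--18.
\bibitem{BMP} J.~Blasiak, J.~Morse, and A.~Pun, \emph{Demazure crystals and
the Schur positivity of Catalan functions}, Invent. Math. \textbf{236}
(2024).
\bibitem{BMPS} J.~Blasiak, J.~Morse, A.~Pun, and D.~Summers, \emph{Catalan
functions and $k$-Schur positivity}, J. Amer. Math. Soc. \textbf{32}
(2019), 921--963.
\bibitem{BMPS2} J.~Blasiak, J.~Morse, A.~Pun, and D.~Summers,
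\emph{$k$-Schur expansions of Catalan functions}, Adv. Math. \textbf{371}
(2020); numbering as in arXiv:1811.02490.
\bibitem{Bro93} B.~Broer, \emph{Line bundles on the cotangent bundle of the
flag variety}, Invent. Math. \textbf{113} (1993), 1--20.
\bibitem{Che10} L.-C.~Chen, \emph{Skew-linked partitions and a
representation-theoretic model for $k$-Schur functions}, Ph.D. thesis,
University of California, Berkeley, 2010.
\bibitem{Dem76} M.~Demazure, \emph{A very simple proof of Bott's theorem},
Invent. Math. \textbf{33} (1976), 271--272.
\bibitem{Hai01} M.~Haiman, \emph{Hilbert schemes, polygraphs and the
Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001),
941--1006.
\bibitem{Kat23} S.~Kato, \emph{A geometric realization of Catalan
functions}, preprint, 2023.
\bibitem{Kat25} S.~Kato, \emph{Categorification of $k$-Schur functions and
refined Macdonald positivity}, arXiv:2505.23202; numbering as in the
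revised version, with the appendix on $m\le2k$.
\bibitem{KM26} A.~Khoroshkin and I.~Makedonskyi, \emph{On fusion product
and $N!/k$-conjecture}, arXiv:2610.07461.
\bibitem{LLMS} T.~Lam, L.~Lapointe, J.~Morse, and M.~Shimozono,
\emph{Affine insertion and Pieri rules for the affine Grassmannian}, Mem.
Amer. Math. Soc. \textbf{208} (2010).
\bibitem{LLM03} L.~Lapointe, A.~Lascoux, and J.~Morse, \emph{Tableau atoms
and a new Macdonald positivity conjecture}, Duke Math. J. \textbf{116}
(2003), 103--146.
\bibitem{LM03} L.~Lapointe and J.~Morse, \emph{Schur function analogs for a
filtration of the symmetric function space}, J. Combin. Theory Ser. A
\textbf{101} (2003), 191--224.
\bibitem{LM05} L.~Lapointe and J.~Morse, \emph{Tableaux on $k+1$-cores,
reduced words for affine permutations, and $k$-Schur expansions}, J.
Combin. Theory Ser. A \textbf{112} (2005), 44--81.
\end{thebibliography}}
\end{document}
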